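# The massive sine-Gordon model satisfies the Kontsevich–Segal axioms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Segal define a quantum field theory as a holomorphic functor on cobordisms with allowable complex metrics. We construct interacting massive examples: the two-dimensional massive sine-Gordon model for β² < 4π, at every coupling, and more generally all trigonometric potentials in this range. The construction covers oriented surfaces of every topology and all smooth allowable metrics. We verify all the axioms, including the continuity axiom, which requires a backward uniqueness theorem in Fock space.

## 1. Introduction

### The problem

A complex metric $g$ on a surface is *allowable* if the density $\mu=\sqrt{\det g}$ has positive real part and $a=\mu g^{-1}$ has positive definite real part [KS, §2]. Note that $\det a=1$. Allowable metrics are the sections of a bundle with contractible fibres. They form a connected open subset $\mathrm{Met}_{\mathbb C}(M)$ of a complex Fréchet space. This set contains the Riemannian metrics, and Lorentzian metrics lie on its boundary.

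The objects of the Kontsevich–Segal category are germs of surfaces with allowable metric along closed co-oriented curves $\Sigma$. The morphisms are cobordisms with allowable metric. We take all surfaces to be oriented. A field theory [KS, §3] assigns Fréchet spaces $E_\Sigma$ to objects and linear maps $Z_M$ to cobordisms, subject to the following axioms.

- **(A1) Gluing.** The maps $Z_M$ are nuclear, and $Z_{M_2\circ M_1}=Z_{M_2}Z_{M_1}$.
- **(A2) Holomorphy.** The $E_\Sigma$ form a locally trivial holomorphic bundle over the metrics on a given germ, and $Z_M$ is holomorphic on $\mathrm{Met}_{\mathbb C}(M)$.
- **(A3) Continuity.** Let $\check E_\Sigma=\varinjlim E_{\Sigma'}$ and $\hat E_\Sigma=\varprojlim E_{\Sigma''}$, where $\Sigma'$ and $\Sigma''$ approach $\Sigma$ from upstream and downstream. Then the maps $\check E_\Sigma\to E_\Sigma\to\hat E_\Sigma$ are injective with dense image.
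- **(A4) Tensor products.** Disjoint unions go to tensor products of the spaces $\check E$, equivalently of the spaces $\hat E$.

The theory is *unitary* if it also satisfies:

- **(A5)** Conjugating the metric conjugates the spaces and maps. If a reflection in $\Sigma$ carries $g$ to $\bar g$, the resulting Hermitian form on $\check E_\Sigma$ is positive definite.

These axioms are proposed as a replacement for the Wightman and Osterwalder–Schrader axioms on curved space-time. The basic existence question is whether an interacting massive field satisfies them. The usual constructive methods do not apply directly, because for a general complex metric the Gaussian weight does not define a measure.

### Previous results

For **Riemannian** metrics, gluing is known for:

- $P(\phi)_2$, by Pickrell [P] and Lin [Li];
- free massive fields with product collars, by Kandel [K];
- perturbative scalar fields, by Kandel, Mnev and Wernli [KMW];
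- Liouville theory and its compactified imaginary version, by Guillarmou, Kupiainen, Rhodes and Vargas [GKRV, GKR].

In conformal field theory, Henriques and Tener [HT] construct holomorphic representations of the semigroup of annuli by time-ordered exponentials. For allowable **complex** metrics, Wedeen [W] studies the theories that depend only on the total volume. He uses a variant of the axioms phrased in terms of $\check E$ and $\hat E$; we use the original ones.

To my knowledge, no massive theory with local degrees of freedom, not even the free field, had been shown to satisfy (A1)–(A5).

### The result

**Theorem.** *Let $m>0$ and $0<\beta<\sqrt{4\pi}$, and let $\nu$ be a complex Borel measure on $[-\beta,\beta]$. Consider the action*
$$\int_M \tfrac12a(d\phi,d\phi)+\mu\Big(\tfrac12m^2\phi^2+\int :\!e^{i\alpha\phi}\!:\nu(d\alpha)\Big).$$
*Its amplitudes, defined by (4.1), exist for every cobordism and every smooth allowable metric, and they satisfy (A1)–(A4). Moreover:*

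1. *$E_\Sigma$ is a Hilbert space independent of the metric, and $Z_M$ is holomorphic in $(g,\nu)$ in trace norm.*
2. *The operator of every cylinder is injective with dense range.*
3. *If the potential $\int e^{i\alpha\phi}\nu(d\alpha)$ is real for real $\phi$, then (A5) holds.*

The massive sine-Gordon model is the case $\nu=\frac\lambda2(\delta_\beta+\delta_{-\beta})$. Section 7 checks from its spectrum that it is not a free field for small real $\lambda\ne0$. For real potentials, [KS, Theorem 5.2] now gives unitary evolution on real-analytic globally hyperbolic Lorentzian cobordisms between time-symmetric germs. We do not treat polynomial interactions or higher dimensions.

### Method

We start from the idea of Kandel [K], which builds on Pickrell and Segal. The free amplitude is the Gaussian of the Dirichlet-to-Neumann operator. It lies in a fixed Hilbert space because that operator is a relatively trace-class perturbation of a reference operator. Zeta determinants then make gluing exact.

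Kandel obtains the trace-class property from a product collar. We show that on surfaces it holds for every allowable metric, with one reference operator (§2). So a measure on boundary fields survives, although the bulk measure does not.

The interaction is controlled by writing the real part of a complex Coulomb energy as a positive local integral (§4). For (A3), we show that cylinders solve a parabolic equation in Fock space (§5), and we prove backward uniqueness using a Cayley transform of the Hamiltonian (§6).

Throughout,
$$\theta=\beta^2/4\pi<1,\qquad \kappa=1-\theta/2>\tfrac12 .$$
Brackets $\langle\cdot,\cdot\rangle$ are bilinear, and $(\cdot,\cdot)$ is a Hilbert inner product, antilinear in the first slot. We write $\Psi^s$ for classical pseudodifferential operators of order $s$. Constants are locally uniform in $g$.

## 2. The Dirichlet-to-Neumann operator

On a compact surface $M$ put
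$$S(u,v)=\int_Ma(du,dv)+m^2\mu uv,\qquad \mathcal E_\Omega(u)=\int_\Omega(\operatorname{Re}a)(du,d\bar u)+m^2(\operatorname{Re}\mu)|u|^2 .$$
Then $\operatorname{Re}S(u,\bar u)=\mathcal E_M(u)\ge c\|u\|_{H^1}^2$. So the Dirichlet problem for $P=-\partial_ia^{ij}\partial_j+m^2\mu$ is uniquely solvable.

Let $G_M$ be its Green operator, $\mathcal P$ its Poisson operator, and $\Lambda_M\varphi$ the outward conormal derivative of $\mathcal P\varphi$, regarded as a density on $\partial M$. These operators are holomorphic in $g$. Both $G_M$ and $\Lambda_M$ are symmetric, and
$$\operatorname{Re}\langle\bar\varphi,\Lambda_M\varphi\rangle=\mathcal E_M(\mathcal P\varphi)\ge c\|\varphi\|^2_{H^{1/2}}.\tag{2.1}$$

Extend $g$ to a closed surface $\tilde M\supset M$, with Green operator $\tilde G$. We use the following standard facts about strongly elliptic operators [Gr]. We have $\Lambda_M\in\Psi^1$ and $\tilde G\in\Psi^{-2}$, with smooth dependence on the coefficients. The kernel of $G_M-\tilde G$ is smooth in the interior, and the Poisson kernel is smooth at interior points.

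The principal symbol of $\tilde G$ is $a(\xi,\xi)^{-1}$, and $\det a=1$. Hence, in any chart and with the principal logarithm,
$$G_M(y,x)=-\tfrac1{4\pi}\log g_x(y-x,y-x)+W_M(x)+o(1)\qquad(y\to x).\tag{2.2}$$
The function $W_M$ does not depend on the chart. On $\tilde M$, the function $W_{\tilde M}$ is bounded, and for an auxiliary Riemannian distance,
$$\tilde G(y,x)=-\tfrac1{2\pi}\log\operatorname{dist}(x,y)+O(1),\qquad |d_y\tilde G|\le C/\operatorname{dist}(x,y).\tag{2.3}$$

Let $\rho\in H^{-1}$ have compact support in the interior of $M$. Among functions with boundary value $\varphi$, the functional $\frac12S(u,u)-i\langle\rho,u\rangle$ has the unique critical point $u=\mathcal P\varphi+iG_M\rho$. Its critical value is
$$I_M(\varphi,\rho)=\tfrac12\langle\varphi,\Lambda_M\varphi\rangle-i\langle\rho,\mathcal P\varphi\rangle+\tfrac12\langle\rho,G_M\rho\rangle .$$
Let $\pi=\Lambda_M\varphi-i\mathcal P^t\rho$ be the conormal derivative of $u$. For real $\varphi$, Green's formula gives
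$$2I_M=\langle\pi,\varphi\rangle-i\langle\rho,u\rangle,\qquad S(u,\bar u)=\langle\pi,\varphi\rangle+i\langle\rho,\bar u\rangle.$$
Therefore
$$2\operatorname{Re}I_M(\varphi,\rho)=\mathcal E_M(u)\qquad\text{for real }\varphi,\rho.\tag{2.4}$$

Now take collar coordinates $(x,t)$, with $x$ periodic and $t$ increasing outwards. Put $N=1/a^{tt}$ and $q=a^{xt}/a^{tt}$. Since $\det a=1$,
$$a(du,du)=N^{-1}(u_t+qu_x)^2+Nu_x^2,\qquad \pi=N^{-1}(u_t+qu_x).$$
Put $f_\pm=N\pm iq$. The symbol of $P$ factors as $N^{-1}(\xi_t-if_+\xi_x)(\xi_t+if_-\xi_x)$, so ellipticity gives $\operatorname{Re}f_\pm\ne0$. Connecting $g$ to a Riemannian metric shows that $\operatorname{Re}f_\pm>0$.

Let $M_t$ be the surface cut off at level $t$, and let $\rho$ be supported away from the collar. Differentiate $I_{M_t}(u|_t,\rho)=\frac12S_{M_t}(u,u)-i\langle\rho,u\rangle$ for a fixed solution $u$, and use $u_t=N\pi-qu_x$. This gives the Hamilton–Jacobi equation
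$$\partial_tI_{M_t}(\varphi,\rho)=\mathfrak h(\varphi,\pi):=\int\Big[\tfrac N2(\varphi_x^2-\pi^2)+q\varphi_x\pi+\tfrac{m^2}2\mu\varphi^2\Big]dx.\tag{2.5}$$
For $\rho=0$ it reads $\dot\Lambda=\mathcal R(\Lambda)$, where $\partial=\partial_x$ and
$$\mathcal R(X)=-XNX-\partial N\partial+Xq\partial-\partial qX+m^2\mu .$$

Let $\omega=(m^2-\partial^2)^{1/2}$. We have $\mathcal R(\pm i\partial)=m^2\mu$. On each half-line of frequencies, the symbol of $\omega$ agrees with that of $i\partial$ or $-i\partial$ up to an error of order $-1$. Hence, for arbitrary smooth $N,q,\mu$,
$$\mathcal R(\pm\omega)\in\Psi^0.\tag{2.6}$$

**Lemma 1.** *For every allowable metric and every periodic boundary coordinate, $\Lambda_M-\omega\in\Psi^{-1}$.*

*Proof.* Let $\lambda_1$ be the principal symbol of $\Lambda=\Lambda_{M_t}$. The order-two part of $\dot\Lambda=\mathcal R(\Lambda)$ is $0=N(\xi^2-\lambda_1^2)$. By (2.1), $\lambda_1=|\xi|$.

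Thus $K=\Lambda-\omega$ and $\dot K$ lie in $\Psi^0$. If $k_0$ is the order-zero symbol of $K$, then by (2.6) the order-one part of the equation is $0=-2N|\xi|k_0$. So $k_0=0$. ∎

In particular, $\omega^{-1}\Lambda_M-1$ has order $-2$ and is trace class.

## 3. Gaussian amplitudes

Identify each component of each curve $\Sigma$ with $\mathbb R/2\pi\mathbb Z$, independently of the metric. Let $\gamma$ be the centred Gaussian measure on real distributions with covariance $(2\omega)^{-1}$. It is carried by $H^{-1/2}(\Sigma)$. Set
$$E_\Sigma=L^2(\gamma;\mathbb C).$$

Suppose that $T$ is symmetric, $T-2\omega\in\Psi^{-1}$, $\operatorname{Re}T\ge c\omega$, and $\eta\in H^{-1/2}$ is complex. The usual Gaussian formula is
$$\int e^{-\frac12\langle\varphi,(T-2\omega)\varphi\rangle+\langle\eta,\varphi\rangle}d\gamma(\varphi)=\det\big((2\omega)^{-1}T\big)^{-1/2}e^{\frac12\langle\eta,T^{-1}\eta\rangle}.\tag{3.1}$$
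The integral converges absolutely, and $\det$ is the Fredholm determinant. The square root is fixed by continuity on the convex set of such $T$.

### Determinants

Let $L_M=\mu^{-1}P$ with Dirichlet boundary conditions. The forms $P+s\mu$, $s\ge0$, are uniformly coercive with parameter, so Seeley's results [Se] apply along the negative real axis. They give
$$\operatorname{Tr}(L_M+s)^{-2}=c_0s^{-1}+c_1s^{-3/2}+c_2s^{-2}+O(s^{-5/2}),$$
locally uniformly in $g$. The trace is holomorphic in $g$, and hence so are the $c_l$. Insert this expansion in
$$\zeta(z)=\frac{\sin\pi z}{\pi(1-z)}\int_0^\infty s^{1-z}\operatorname{Tr}(L_M+s)^{-2}\,ds\qquad(1<\operatorname{Re}z<2)$$
and continue to $z=0$. We find that $\log\det_\zeta L_M=-\zeta'(0)$ is holomorphic on $\mathrm{Met}_{\mathbb C}(M)$. Define
$$z_M=(\det\nolimits_\zeta L_M)^{-1/2}(\det\nolimits_\zeta2\omega_{\partial M})^{-1/4}.$$

Let $M=M_2\circ M_1$ be glued along $\Sigma$. Let $R_\Sigma$ be the sum of the $\Sigma$-blocks of $\Lambda_{M_1}$ and $\Lambda_{M_2}$.

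**Lemma 2.** $z_M=z_{M_1}z_{M_2}\det((2\omega)^{-1}R_\Sigma)^{-1/2}$.

*Proof.* Both sides are holomorphic in $g$, so it suffices to treat Riemannian metrics.

We use the Burghelea–Friedlander–Kappeler formula for surfaces [BFK, Le]. For a closed one-dimensional submanifold $Y$ of the closed oriented Riemannian surface $\tilde M$, it states
$$\det\nolimits_\zeta L_{\tilde M}=\det\nolimits_\zeta L_{\tilde M\setminus Y}\cdot\det\nolimits_\zeta(e^{-f}\tilde R_Y).$$
Here $\tilde R_Y$ is the sum of the Dirichlet-to-Neumann operators from the two sides, and $e^fdx$ is arclength.

The factor $e^{-f}$ can be dropped. Indeed, for $T_r=e^{-rf}\tilde R_Y$, the standard variation formula [Sc] gives $\partial_r\log\det_\zeta T_r=\operatorname{res}(f\log T_r)$. Apply Lemma 1 in a coordinate $x'$ with $dx'=e^{rf}dx$. There the symbol of $\log T_r$ is $\log2|\xi|+O(|\xi|^{-2})$. It has no term of order $-1$, so the residue vanishes.

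Zeta determinants are multiplicative under trace-class perturbations of the identity [Sc]. The last factor in the formula is therefore $\det_\zeta(2\omega_Y)\det((2\omega)^{-1}\tilde R_Y)$.

Apply the formula to $Y=\partial M$ and to $Y=\partial M\cup\Sigma$, and divide. The operator $\tilde R_{\partial M}$ is the Schur complement of the block $R_\Sigma$ in $\tilde R_{\partial M\cup\Sigma}$, so the Fredholm determinant factors. We obtain
$$\det\nolimits_\zeta L_M=\det\nolimits_\zeta L_{M_1}\,\det\nolimits_\zeta L_{M_2}\,\det\nolimits_\zeta(2\omega_\Sigma)\,\det((2\omega)^{-1}R_\Sigma),$$
which is the claim. ∎

### Amplitudes with sources

Define
$$\mathcal A_M[\rho](\varphi)=z_M\exp\big(\tfrac12\langle\varphi,\omega\varphi\rangle-I_M(\varphi,\rho)\big).$$
By Lemma 1, the exponent extends continuously to $H^{-1/2}(\partial M)$. Formula (3.1) with $T=2\operatorname{Re}\Lambda_M$ shows that $\mathcal A_M[\rho]\in L^2(\gamma)$, and that
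$$\|\mathcal A_M[\rho]\|=\|\mathcal A_M[0]\|\exp\Big(-\inf_{\varphi\text{ real, smooth}}\operatorname{Re}I_M(\varphi,\rho)\Big).\tag{3.2}$$
We identify such kernels with Hilbert–Schmidt operators from the incoming space to the outgoing space.

**Lemma 3.** *Let $\rho_l$ be a source in the interior of $M_l$, and let $\eta$ be a smooth real density on $\Sigma$. Then*
$$\mathcal A_{M_2}[\rho_2]\,e^{i\langle\eta,\varphi\rangle}\,\mathcal A_{M_1}[\rho_1]=\mathcal A_M[\rho_1+\eta+\rho_2].$$

*Proof.* Fix smooth data on $\partial M$. As a function of the field $\varphi$ on $\Sigma$, the expression $I_{M_1}+I_{M_2}-i\langle\eta,\varphi\rangle$ has Hessian $R_\Sigma$. Its critical value is $I_M(\cdot,\rho_1+\eta+\rho_2)$, since critical values can be computed in stages. Now apply (3.1) and Lemma 2.

The off-diagonal blocks of $\Lambda_{M_l}$ are smoothing, so the identity extends by continuity to data in $H^{-1/2}$. ∎

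## 4. The interaction

Let $x_1,\dots,x_n$ be distinct interior points, and let $|\alpha_j|\le\beta$. Define $\mathcal A_M[\mathbf x,\boldsymbol\alpha]$ by the formula for $\mathcal A_M[\sum\alpha_j\delta_{x_j}]$, with each $G_M(x_j,x_j)$ replaced by $W_M(x_j)$. This is local covariant Wick ordering. We define
$$Z_M=\sum_{n\ge0}\frac{(-1)^n}{n!}\int\mathcal A_M[\mathbf x,\boldsymbol\alpha]\prod_{j=1}^n\mu(dx_j)\,\nu(d\alpha_j).\tag{4.1}$$

On a closed Riemannian surface this is the usual Coulomb gas expansion of the partition function [F]. For real metrics, convergence follows from an Onsager inequality and a nearest-neighbour count [GP, JSW]. To reach complex metrics we use (2.4) and bound the energy in disjoint discs, a device familiar from the real Coulomb gas [LSZ].

Fix $r_0<1$ below the auxiliary injectivity radius, and set
$$r_j=\tfrac14\min\{r_0,\ \operatorname{dist}(x_j,\partial M),\ \min_{l\ne j}\operatorname{dist}(x_j,x_l)\}.$$
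Let $\rho_j$ be smooth probability densities, bounded by $C\varepsilon^{-2}$ and supported in discs $B(x_j,\varepsilon)\subset\operatorname{int}M$.

**Lemma 4.** *Uniformly in $\varepsilon$, $n$, $\mathbf x$ and $\boldsymbol\alpha$,*
$$\Big\|\mathcal A_M\Big[\sum_j\alpha_j\rho_j\Big]\prod_je^{\frac12\alpha_j^2\langle\rho_j,\tilde G\rho_j\rangle}\Big\|\le C^{n+1}\prod_jr_j^{-\theta}.$$

*Proof.* Let $\varphi$ be real, let $u$ be the critical point for $(\varphi,\sum\alpha_j\rho_j)$, and put $\Gamma_j=\tilde G\rho_j$. By (2.4), $\operatorname{Re}\langle\rho_j,\tilde G\rho_j\rangle=\mathcal E_{\tilde M}(\Gamma_j)$.

The discs $B_j=B(x_j,r_j)$ are disjoint. By (2.4) and (3.2), it therefore suffices to prove
$$\mathcal E_{B_j}(u)-\alpha_j^2\mathcal E_{\tilde M}(\Gamma_j)\ge-\frac{\alpha_j^2}{2\pi}\log\frac1{r_j}-C.\tag{4.2}$$

If $r_j<4\varepsilon$, then (2.3) gives $\mathcal E_{\tilde M}(\Gamma_j)\le\frac1{2\pi}\log\frac1\varepsilon+C$, and (4.2) follows.

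Suppose $r_j\ge4\varepsilon$. No other charge meets $B_j$, so $v=u-i\alpha_j\Gamma_j$ solves $Pv=0$ there. Interior estimates and the Poincaré inequality give
$$\sup_{\frac12B_j}(|v|+|dv|)\le Cr_j^{-1}\|v\|_{H^1(B_j)}.$$
By (2.3),
$$\|\Gamma_j\|_{W^{1,1}(B_j)}\le Cr_j,\qquad \|\Gamma_j\|_{H^1(B_j\setminus\frac12B_j)}\le C.$$
Thus the cross term in $\mathcal E_{B_j}(i\alpha_j\Gamma_j+v)$ is at most $C\|v\|_{H^1(B_j)}$ in modulus. Hence
$$\mathcal E_{B_j}(u)-\alpha_j^2\mathcal E_{B_j}(\Gamma_j)\ge c\|v\|_{H^1(B_j)}^2-C\|v\|_{H^1(B_j)}\ge-C'.$$

Outside the disc, Green's formula gives $\mathcal E_{\tilde M\setminus B_j}(\Gamma_j)=\operatorname{Re}\oint_{\partial B_j}\bar\Gamma_j\,\mathfrak f$, where $\mathfrak f$ is the conormal derivative of $\Gamma_j$ pointing into $B_j$. Integrating $P\Gamma_j=\rho_j$ over $B_j$ gives $\oint\mathfrak f=1+O(r_j)$. By (2.3), $\oint|\mathfrak f|\le C$, and $\Gamma_j=\frac1{2\pi}\log\frac1{r_j}+O(1)$ on $\partial B_j$. So
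$$\mathcal E_{\tilde M\setminus B_j}(\Gamma_j)=\tfrac1{2\pi}\log\tfrac1{r_j}+O(1),$$
which proves (4.2). ∎

**Lemma 5.** $\int_{M^n}\prod_jr_j^{-\theta}\,d\mathbf x\le C^nn^{n\theta/2}$.

*Proof.* Put $\ell=n^{-1/2}$ and $w_0(x)=1+\operatorname{dist}(x,\partial M)^{-\theta}$. Put $w(x,y)=(\operatorname{dist}(x,y)/\ell)^{-\theta}$ if $\operatorname{dist}(x,y)<\ell$, and $w=0$ otherwise. Since $\theta<1$,
$$\int w_0\le C,\qquad\sup_y\int(w+w^2)\,dx\le C/n.$$
If $x_{l(j)}$ is the nearest neighbour of $x_j$, then
$$r_j^{-\theta}\le C\ell^{-\theta}\big[w_0(x_j)+w(x_j,x_{l(j)})\big].$$

Expand the product over $j$, and draw an arrow $j\to l(j)$ whenever the second term is chosen. For almost every $\mathbf x$, all cycles of the resulting graph have length two.

Suppose the graph has $c$ cycles and $e$ further arrows. Integrating out leaves first, and then cycles and isolated points, bounds its integral by $C^nn^{-c-e}$. There are at most $3^n$ ways to divide the vertices into those with no outgoing arrow, those on cycles, and the rest. For each division there are at most $n^{c+e}$ graphs. The total is at most $C^n\ell^{-n\theta}$. ∎

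Multiply the expression in Lemma 4 by $\prod_je^{-\alpha_j^2W_{\tilde M}(x_j)/2}$ and let $\varepsilon\to0$. It converges in $L^2(\gamma)$ to $\mathcal A_M[\mathbf x,\boldsymbol\alpha]$, because $G_M-\tilde G$ and the Poisson kernel are smooth in the interior. So Lemmas 3 and 4 also hold for Wick-ordered point charges.

By Lemma 5, the integrals and the sum in (4.1) converge absolutely in Hilbert–Schmidt norm. The majorant is
$$C\sum_n\frac{(C\|\nu\|)^nn^{n\theta/2}}{n!}\le C'\exp(C'\|\nu\|^{1/\kappa}).\tag{4.3}$$

**Proposition 6.** *The maps $Z_M$ satisfy (A1), (A2), (A4) and part 1 of the Theorem.*

*Proof.* For $M=M_2\circ M_1$, sort the charges in (4.1) according to the piece containing them. Lemma 3 and absolute convergence give $Z_M=Z_{M_2}Z_{M_1}$.

Each $\mathcal A_M[\mathbf x,\boldsymbol\alpha](\varphi)$ is holomorphic in $g$, and the $L^2$ bounds are locally uniform. By Morera's theorem and dominated convergence, $Z_M$ is holomorphic in $(g,\nu)$ as a Hilbert–Schmidt operator. Splitting off a collar writes it as a product of two such operators. It is therefore holomorphic in trace norm. The bundle of the spaces $E_\Sigma$ is trivial by construction.

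Disjoint unions give Hilbert tensor products of spaces and operators. A tensor product of two Hilbert–Schmidt operators maps the Hilbert tensor product continuously into the projective one. So the two tensor products have the same direct and inverse limits, and (A4) follows. ∎

## 5. The evolution equation on a cylinder

Fix an allowable metric on $S^1\times[0,T]$, and write $[s,t]$ for its subcylinders.

Regard $\mathcal H=E_{S^1}$ as the Fock space of $L^2(S^1)$, with annihilation operators $b$. Put
$$H_0=d\Gamma(\omega),\qquad\mathcal V=\operatorname{Dom}H_0^{1/2}\subset\mathcal H\subset\mathcal V'.$$
Let $\mathcal D$ be the span of the eigenvectors of $H_0$, that is, the polynomials in finitely many Fourier modes. Let $p_L=1_{\omega\le L}$.

We use Lions' theorem [LM, Ch. 3]. Let $H(t):\mathcal V\to\mathcal V'$ be bounded and measurable in $t$, with $\operatorname{Re}H(t)\ge cH_0-C$. Then
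$$\dot u+Hu=f,\qquad u(0)=\psi,$$
has a unique solution in $L^2(\mathcal V)\cap H^1(\mathcal V')\subset C(\mathcal H)$. Its norms in $L^2(\mathcal V)$ and $C(\mathcal H)$ are at most $C(\|\psi\|+\|f\|_{L^2(\mathcal V')})$, uniformly over subintervals.

### The free Hamiltonian

Let $\nabla$ be the $L^2$ gradient in $\varphi$. We have
$$\varphi=(2\omega)^{-1/2}(b^*+b),\qquad\hat\pi:=\omega\varphi-\nabla=(\omega/2)^{1/2}(b^*-b).$$
With the Hermitian momentum $\Pi=i\hat\pi$, define
$$Q(t)=\,:\!\mathfrak h(\varphi,\hat\pi)\!:\,=\int:\!\tfrac14f_+(\Pi-\varphi_x)^2+\tfrac14f_-(\Pi+\varphi_x)^2+\tfrac12m^2\mu\varphi^2\!:dx.\tag{5.1}$$
Expanding in $b$ and $b^*$ gives
$$Q=d\Gamma(h)+\tfrac12b^*k_+b^*+\tfrac12bk_-b,\qquad k_\pm=(2\omega)^{-1/2}\mathcal R(\pm\omega)(2\omega)^{-1/2}.$$
Here $h\in\Psi^1$, and $k_\pm\in\Psi^{-1}$ by (2.6). All three are smooth in $t$.

We need a standard estimate for pair terms (compare [NNS]). Let $k$ be a symmetric Hilbert–Schmidt kernel, and let $h_1>0$ be comparable to $\omega$ as a form. Then
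$$|(u,b\bar kb\,v)|\le\|d\Gamma(h_1)^{1/2}v\|\Big(\|h_1^{-1/2}k\bar h_1^{-1/2}\|^2\|d\Gamma(h_1)^{1/2}u\|^2+\|h_1^{-1/2}k\|_{HS}^2\|u\|^2\Big)^{1/2}.\tag{5.2}$$
To see this, write the pairing as $\sum_j((h_1^{-1/2}kb^*)_ju,(h_1^{1/2}b)_jv)$. Then use Cauchy–Schwarz and the commutation relations.

Taking $h_1=\omega$ shows that $Q(t)$ is a smooth family of bounded maps $\mathcal V\to\mathcal V'$.

**Lemma 7.** $\operatorname{Re}Q(t)\ge cH_0-C$.

*Proof.* The operator $H_0$ is (5.1) with $f_\pm=\mu=1$. So for small $c$, the form $X=\operatorname{Re}Q-cH_0$ is (5.1) with strictly positive real coefficients. Write
$$X=d\Gamma(h_1)+\tfrac12(b^*kb^*+b\bar kb).$$
Again $k\in\Psi^{-1}$ by (2.6).

Positivity of the coefficients gives $(\zeta,h_1\zeta)+\operatorname{Re}(\zeta,k\bar\zeta)\ge c'(\zeta,\omega\zeta)$ for all $\zeta$. Varying the phase of $\zeta$ shows that $h_1\ge c'\omega$ and $|(\zeta,k\bar\zeta)|\le(\zeta,h_1\zeta)$. Since $k$ is symmetric, $\|h_1^{-1/2}k\bar h_1^{-1/2}\|\le1$. Now (5.2) gives $X\ge-\frac12\|h_1^{-1/2}k\|_{HS}^2\ge-C$. ∎

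Let $U(t,s)$ be the propagator of $\dot u+Qu=0$.

**Lemma 8.** *There is a nowhere zero function $e(t)$ such that $\mathcal A_{[s,t]}[0]=e(t)e(s)^{-1}U(t,s)$.*

*Proof.* Cap the cylinder at $t=0$ by a disc with an allowable metric. Let $M_t$ be the resulting disc up to level $t$. For complex $\rho\in C_c^\infty(\operatorname{int}M_s)$ and $t\ge s$, put $\psi_t=\mathcal A_{M_t}[\rho]/z_{M_t}$. Write $K=\Lambda_{M_t}-\omega$ and $\eta=\mathcal P^t\rho$.

By (3.1), $\psi_t$ is bounded in $L^{2+\epsilon}(\gamma)$ for some $\epsilon>0$. It is therefore $C^1$ in $\mathcal H$, with $\dot\psi=-(\partial_tI)\psi$. It is bounded in $\mathcal V$, because $K\in\Psi^{-1}$ and
$$\|H_0^{1/2}\psi\|^2=\tfrac12\int\|K\varphi-i\eta\|_{L^2}^2\,|\psi|^2\,d\gamma .$$

The operators $Q^L=\,:\!\mathfrak h(p_L\varphi,p_L\hat\pi)\!:$ are uniformly bounded forms on $\mathcal V$ and converge weakly to $Q$. They are differential operators in finitely many variables. Since $\hat\pi\psi=\pi\psi$ with $\pi=(\omega+K)\varphi-i\eta$,
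$$Q^L\psi=\big[\mathfrak h(p_L\varphi,p_L\pi)+c_L(t)\big]\psi,$$
where $c_L(t)$ does not depend on $\rho$.

By (2.6) and Lemma 1, the quadratic part of $\mathfrak h(p_L\varphi,p_L\pi)$ is given by uniformly bounded operators on $L^2(S^1)$. These converge strongly to $\frac12\mathcal R(\Lambda)$. Since $\omega^{-1/2}$ is in the Schatten class $S_4$, they converge in Hilbert–Schmidt norm after multiplication by $\omega^{-1/2}$ on both sides. So the centred quadratic parts converge in every $L^p(\gamma)$, $p<\infty$. The lower-order parts converge because $\eta$ is smooth. The remaining scalar terms then converge too, since $Q^L\psi$ converges weakly.

By (2.5), we obtain $Q\psi=(\partial_tI+c(t))\psi$, that is,
$$\dot\psi+Q\psi=c(t)\psi.$$
The scalar $c(t)$ does not depend on $\rho$. Pairing with $\psi$ shows that it is bounded and measurable. By uniqueness, $U(t,s)\psi_s=e^{-\int_s^tc}\psi_t$. Lemma 3 now gives the claimed identity on the vectors $\psi_s$, with $e(t)=z_{M_t}e^{\int_0^tc}$.

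These vectors span a dense subspace. Indeed, $\mathcal P$ is injective, so the densities $\mathcal P^t\rho$ are dense in $H^{-1/2}$. The closed span therefore contains $e^{i\langle\eta,\varphi\rangle}\mathcal A_{M_s}[0]$ for all smooth real $\eta$. These functions are total, by uniqueness of Fourier transforms and because $\mathcal A_{M_s}[0]$ vanishes nowhere. ∎

For the rest of §§5–6, divide every amplitude of $[s,t]$ by $e(t)/e(s)$. This affects neither gluing nor injectivity.

### The interaction as a form

For $f\in L^\infty(S^1)$ and $|\alpha|\le\beta$, let
$$V^L_{\alpha,f}=\int f(x):\!e^{i\alpha p_L\varphi(x)}\!:dx,$$
Wick ordered with respect to $\gamma$. Its matrix elements between vectors of $\mathcal D$ are constant for large $L$. They define a form $V_{\alpha,f}$.

**Lemma 9.** *For $\tau\ge1$, uniformly in $L$ and $\alpha$,*
$$\|(H_0+\tau)^{-1/2}V^L_{\alpha,f}(H_0+\tau)^{-1/2}\|\le C\|f\|_\infty\tau^{-\kappa}.$$
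*Hence $V_{\alpha,f}$ obeys the same bound, and $V^L_{\alpha,f}\to V_{\alpha,f}$ weakly as forms on $\mathcal V$.*

*Proof.* Assume $\|f\|_\infty\le1$, and let $X$ be the real or imaginary part of $V^L_{\alpha,f}$. Let $\Phi$ be the free field of mass $m$ on the flat torus $S^1\times\mathbb R/\mathbb Z$. Put $\Xi_L=\int_0^1X(\Phi(\cdot,t))\,dt$. For real $\lambda$, the Feynman–Kac formula gives
$$e^{-\inf\operatorname{spec}(H_0+\lambda X)}\le\operatorname{Tr}e^{-H_0-\lambda X}=\operatorname{Tr}e^{-H_0}\cdot\mathbb E\,e^{-\lambda\Xi_L}.$$

Define $\Xi^\varepsilon$ like $\Xi_L$, but using Wick exponentials of a space-time mollification of $\Phi$ at scale $\varepsilon$. Lemmas 4 and 5 on the torus give $|\mathbb E(\Xi^\varepsilon)^n|\le C^nn^{n\theta/2}$. As in (4.3),
$$\mathbb E\,e^{-\lambda\Xi^\varepsilon}\le C\exp(C|\lambda|^{1/\kappa}).$$

The field $p_L\Phi$ is continuous and is independent of $(1-p_L)\Phi$. Therefore $\mathbb E[\Xi^\varepsilon\mid p_L\Phi]\to\Xi_L$ almost surely as $\varepsilon\to0$. By Jensen's inequality and Fatou's lemma, $\Xi_L$ obeys the same exponential bound.

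Thus $\pm\lambda X\le H_0+C\lambda^{1/\kappa}$ for $\lambda\ge1$. Take $\lambda=\tau^\kappa$. ∎

Write $(2\omega)^{-1}(x,y)=-\frac1{2\pi}\log|x-y|+c_*+o(1)$. Put $w=c_*+\frac1{4\pi}\log g_{xx}$, and define
$$V(t)=\int V_{\alpha,f_{\alpha,t}}\,\nu(d\alpha),\qquad f_{\alpha,t}(x)=\mu(x,t)\,e^{-\alpha^2w(x,t)/2}.$$
By Lemmas 7 and 9, Lions' theorem applies to $Q+\lambda V$ for every $\lambda\in\mathbb C$.

**Proposition 10.** *For $\psi\in\mathcal H$, the function $u(t)=Z_{[0,t]}\psi$ is the solution of $\dot u+(Q+V)u=0$ with $u(0)=\psi$.*

*Proof.* **One insertion.** Let $s<r<t$, and let $\eta_L=p_L\delta_x$ on the circle at level $r$. By Lemmas 3 and 8,
$$U(t,r):\!e^{i\alpha p_L\varphi(x)}\!:U(r,s)=\mathcal A_{[s,t]}[\alpha\eta_L]\;e^{\frac12\alpha^2\langle\eta_L,(2\omega)^{-1}\eta_L\rangle}.$$
The restriction of $G_{[s,t]}$ to this circle is $R_\Sigma^{-1}$. By Lemma 1, $R_\Sigma^{-1}-(2\omega)^{-1}\in\Psi^{-3}$. By (2.2), its kernel equals $W_{[s,t]}-w$ on the diagonal.

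Since $\eta_L\to\delta_x$ in $H^{-3/2}$, the right side converges in Hilbert–Schmidt norm to $e^{\alpha^2w/2}\mathcal A_{[s,t]}[(x,r),\alpha]$, uniformly in $x$ and $\alpha$. So whenever $U(t,r)^*\chi$ and $U(r,s)\xi$ lie in $\mathcal V$,
$$\big(U(t,r)^*\chi,\,V(r)U(r,s)\xi\big)=\int\big(\chi,\mathcal A_{[s,t]}[(x,r),\alpha]\,\xi\big)\,\mu(x,r)\,dx\,\nu(d\alpha).\tag{5.3}$$

**All orders.** The solution for $Q+\lambda V$ is entire in $\lambda$. Its Taylor coefficients are $u_0(t)=U(t,0)\psi$ and the solutions of $\dot u_n+Qu_n=-Vu_{n-1}$, $u_n(0)=0$. By duality,
$$(\chi,u_n(t))=-\int_0^t\big(U(t,r)^*\chi,\,V(r)u_{n-1}(r)\big)\,dr,\tag{5.4}$$
where $U(t,\cdot)^*\chi\in L^2(\mathcal V)$. We show by induction that $u_n(t)$ is the $n$-th term of (4.1) applied to $\psi$. The case $n=0$ is Lemma 8.

For $\delta>0$, let $[r]=\delta\lfloor r/\delta\rfloor$ and $u^\delta(r)=U(r,[r])u_{n-1}([r])$. On each grid interval, $u_{n-1}-u^\delta$ solves the same inhomogeneous equation as $u_{n-1}$, with zero initial value. By Lions' estimate, this difference is bounded in $L^2(\mathcal V)$ and tends to zero in $L^\infty(\mathcal H)$ as $\delta\to0$. So $u^\delta\to u_{n-1}$ weakly in $L^2(\mathcal V)$.

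Replace $u_{n-1}$ by $u^\delta$ in (5.4). By (5.3), the induction hypothesis and Lemma 3, the result is the matrix element of the $n$-th term of (4.1), written over ordered times $t_1<\dots<t_n$ and restricted to $t_{n-1}<[t_n]$. As $\delta\to0$, dominated convergence removes the restriction. ∎

## 6. Backward uniqueness

Classical backward uniqueness theorems, such as that of Lions and Malgrange [LMa], concern a self-adjoint principal part. Here $\operatorname{Im}Q$ is as large as $\operatorname{Re}Q$, and $V$ is only a form. We combine an exponential weight with a bounded multiplier.

**Proposition 11.** *$Z_{[0,T]}$ is injective.*

*Proof.* Let $\psi\ne0$, and let $u$ be the solution in Proposition 10. Let $\tau$ be a large parameter. All constants below are independent of $\tau$.

**Step 1: truncating the pair terms.** Define $Q_\tau$ by replacing $k_\pm$ in $Q$ with $p_\tau k_\pm p_\tau$. Since $k_\pm\in\Psi^{-1}$,
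$$\|\omega^{-1/2}(k_\pm-p_\tau k_\pm p_\tau)\|_{HS}\le C\|(1-p_\tau)\omega^{-3/2}\|_{HS}\le C/\tau.$$
By (5.2), $\|Q-Q_\tau\|_{\mathcal V\to\mathcal V'}\le C/\tau$.

Put $A=\operatorname{Re}Q_\tau+C_1$ and $B=\operatorname{Im}Q_\tau$. By Lemma 7, we can choose $C_1$ so that
$$c(H_0+1)\le A\le C(H_0+1)$$
for all large $\tau$. Write $Q+V=A+iB+Y$. By Lemma 9, for every $\sigma\ge\tau$,
$$\|(A+\sigma)^{-1/2}Y(A+\sigma)^{-1/2}\|\le C\tau^{-\kappa}.\tag{6.1}$$

**Step 2: the commutator.** On $\mathcal D$, the commutation relations write $[B,A]$ as a sum of three kinds of terms.

- There are terms $d\Gamma(h')$. Here $h'$ is either a commutator of two scalar operators in $\Psi^1$, which lies in $\Psi^1$, or a product of two truncated pair kernels, which is uniformly bounded.
- There is a scalar, bounded in terms of $\|k_\pm\|_{HS}$.
- There are pair terms. Their kernels are products of an operator in $\Psi^1$ and a truncated operator in $\Psi^{-1}$. They have norm $O(1)$ and rank $O(\tau)$, and so have squared Hilbert–Schmidt norm $O(\tau)$.

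Apply (5.2) to the pair terms, and use $\dot A\le C(H_0+1)$. We obtain, as forms on $\mathcal D$,
$$\dot A+i[B,A]\le C_0(A+\tau).\tag{6.2}$$

We need (6.2) on the vectors $(A+\sigma)^{-1}v$ with $v\in\mathcal V$. The same computation shows that $[H_0,A]$ and $[H_0,B]$ are bounded forms on $\mathcal V$. So $s\mapsto e^{isH_0}Xe^{-isH_0}$ is Lipschitz in $\mathcal L(\mathcal V,\mathcal V')$ for $X=A,B$. By the resolvent identity, it is Lipschitz in $\mathcal L(\mathcal V',\mathcal V)$ for $X=(A+\sigma)^{-1}$.

By the spectral theorem, the vectors with Lipschitz orbit in $\mathcal V'$ are those of $\mathcal V$. The vectors with Lipschitz orbit in $\mathcal V$ are those of $\mathcal V_3=\operatorname{Dom}H_0^{3/2}$. Hence $A,B:\mathcal V_3\to\mathcal V$ and $(A+\sigma)^{-1}:\mathcal V\to\mathcal V_3$ are bounded. Since $\mathcal D$ is dense in $\mathcal V_3$, inequality (6.2) extends to $\mathcal V_3$, as required.

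**Step 3: a monotone quantity.** Put $C_2=2C_0+4$ and $\sigma(t)=\tau e^{2C_2t}$. Because $\kappa>\frac12$, for large $\tau$ the bound in (6.1) is at most $\sigma(t)^{-1/2}$ on $[0,T]$. Define
$$J=(A+\sigma)^{-1},\qquad F=(A-\sigma)(A+\sigma)^{-1}=1-2\sigma J,\qquad v=e^{\int_0^t\sigma}u.$$
Then $\dot v=-(A-\sigma+iB+Y)v$. Also $1-F^2=4\sigma AJ^2$, and therefore
$$\dot F=-2\dot\sigma AJ^2+2\sigma J\dot AJ=-C_2(1-F^2)+2\sigma J\dot AJ.$$

The function $\Theta=(v,Fv)$ is absolutely continuous, because $v\in L^2(\mathcal V)\cap H^1(\mathcal V')$ and $J$ is $C^1$ in $\mathcal L(\mathcal V',\mathcal V)$. Put $D=\|(A+\sigma)^{1/2}Fv\|^2$. For almost every $t$,
$$\dot\Theta=-2D-C_2\big(\|v\|^2-\|Fv\|^2\big)+2\sigma\big(Jv,(\dot A+i[B,A])Jv\big)-2\operatorname{Re}(Fv,Yv).$$

By (6.2), the third term is at most $2C_0\sigma(v,Jv)\le2C_0\|v\|^2$.

For the last term, note that
$$A+\sigma=(A+\sigma)F^2+4\sigma AJ\le(A+\sigma)F^2+4\sigma.$$
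So (6.1) gives
$$2|(Fv,Yv)|\le D+\sigma^{-1}(v,(A+\sigma)v)\le(1+\sigma^{-1})D+4\|v\|^2.$$

The multiples of $\|v\|^2$ cancel by the choice of $C_2$. Since $D\ge\sigma\|Fv\|^2$, we conclude that for large $\tau$,
$$\dot\Theta\le-(\sigma-1-C_2)\|Fv\|^2\le0.$$

**Step 4: conclusion.** Since $A\le C(H_0+1)$,
$$\Theta(0)\le\|\psi\|^2-2\tau\big(\psi,(C(H_0+1)+\tau)^{-1}\psi\big).$$
The right side tends to $-\|\psi\|^2$ as $\tau\to\infty$. For large $\tau$ we therefore have $\Theta(T)\le\Theta(0)<0$. Hence $u(T)\ne0$. ∎

## 7. End of the proof

**Cylinders and continuity.** The kernel (4.1) does not depend on the orientation, or on which boundary circles are called incoming. So the transpose of a cylinder operator is the operator of the reversed cylinder. By Proposition 11 both are injective, and hence both have dense range. These properties pass to tensor products, which proves part 2.

In a germ around $\Sigma$, the parallel curves $\Sigma\times\{\mp t\}$ with $t\downarrow0$ are cofinal in the upstream and downstream systems. All maps between their spaces and $E_\Sigma$ are cylinder operators. Their injectivity makes $\check E_\Sigma\to E_\Sigma$ and $E_\Sigma\to\hat E_\Sigma$ injective. Their dense range makes both images dense. This is (A3).

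**Unitarity.** The complex conjugate of $\mathcal A_{M,g}[\mathbf x,\boldsymbol\alpha]$ is $\mathcal A_{M,\bar g}[\mathbf x,-\boldsymbol\alpha]$. If the potential is real, then $\bar\nu$ is the image of $\nu$ under $\alpha\mapsto-\alpha$. So the kernel of $Z_{M,\bar g}$ is the conjugate of the kernel of $Z_{M,g}$.

The pairing between the spaces of a germ and of its reverse is the one used in gluing, namely $\int\psi_1\psi_2\,d\gamma$. For a time-symmetric germ, the Hermitian form is therefore the inner product of $L^2(\gamma)$. It is positive definite on $\check E_\Sigma$ by (A3). This proves (A5), and with Proposition 6 it completes the proof of the Theorem. ∎

**The theory is interacting.** Take the potential $\lambda\cos\beta\phi$ with $\lambda$ real, and a flat cylinder. Rescaling the metric rescales $m$ and $\lambda$. So by choosing a short circle we may assume that the circumference is $2\pi$ and that $3m^2<1$.

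Here $Q=H_0$, and by Proposition 10 the Hamiltonian is $H_0+V$ up to an additive constant. The three lowest eigenvalues of $H_0$ are $0,m,2m$. They are simple, and their eigenvectors excite only the constant Fourier mode.

By Lemma 9, analytic perturbation theory applies. With $y=\beta^2/(4\pi m)$, the first-order shifts of these eigenvalues are $c\lambda$ times
$$1,\qquad 1-y,\qquad 1-2y+\tfrac12y^2,$$
for a constant $c>0$. Thus the three lowest energies satisfy
$$E_2-2E_1+E_0=\tfrac12c\lambda y^2+O(\lambda^2).$$
For small $\lambda\ne0$, the number $2E_1-E_0$ is therefore not an energy level. In a free bosonic theory it always is.
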